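# Igusa zeta functions and point counts modulo prime powers in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix the number of variables. We give a deterministic algorithm that counts the solutions modulo $p^k$ of an arbitrary system of integer polynomial equations, in time polynomial in $p$, $k$ and the size of the system. We also bound the degree of the Poincaré series of the system polynomially, uniformly in $p$. It follows that the Igusa local zeta function can be computed in polynomial time. No hypothesis is made on the singularities or on the prime. Such algorithms were known for one variable, and for two variables when the degree is bounded.

## 1. Introduction

The number of solutions of a system of congruences modulo $p^k$ is, up to a power of $p$, the volume of a compact $p$-adic set. Such volumes are usually studied by resolving singularities or by cell decomposition. In this paper we study them along one-parameter analytic families, and obtain polynomial bounds.

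### 1.1. Background on counting modulo prime powers

We fix the following data:

- an integer $n\ge1$ and a prime $p$;
- polynomials $f_1,\dots,f_\nu\in\mathbb Z[x_1,\dots,x_n]$ of degree at most $d$, given in dense form, whose coefficients have at most $b$ bits ($d,b\ge2$);
- the number $N_k$ of their common zeros in $(\mathbb Z/p^k)^n$, and the volume $V_k=p^{-nk}N_k$.

Our main question is:

*Can $N_k$ be computed in time polynomial in $k$ and $d$?*

For a system that is smooth modulo $p$, Hensel's lemma expresses $N_k$ through $N_1$. In general a singular solution may or may not lift, and enumeration takes $p^{nk}$ steps.

All the counts together are encoded by the Poincaré series and the Igusa zeta function
$$
P(T)=\sum_{k\ge0}V_kT^k,\qquad Z(T)=\int_{\mathbb Z_p^n}T^{\min_i v(f_i(x))}\,dx=\frac{1-(1-T)P(T)}{T}.
$$
These are rational functions, by Igusa [Igu] for $\nu=1$ and Meuser [Meu] in general. Denef [Den] gave a proof without resolution of singularities.

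### 1.2. Main results

Throughout, $c$ denotes an effectively computable constant depending only on $n$. Its value may change from one occurrence to the next.

**Theorem 1.1** (Theorem 4.1). *There is a deterministic algorithm which computes $N_k$ in $(\nu d\,b\,k\,p)^c$ bit operations.*

**Theorem 1.2** (Theorem 6.1). *For every prime $p$, the numerator and denominator of $P(T)$ have degree at most $(\nu d)^c\,b$. Every pole of $P(T)$ satisfies $T^{e}=p^{h}$ for some integers $1\le e\le(\nu d)^c$ and $|h|\le(\nu d)^c$.*

**Theorem 1.3** (Theorem 6.2). *There is a deterministic algorithm which computes the rational functions $P(T)$ and $Z(T)$ in $(\nu d\,b\,p)^c$ bit operations.*

### 1.3. Comparison with earlier results

1. **One variable.** Zúñiga-Galindo [Zun] computed $Z(T)$ for polynomials with rational roots. Cheng, Gao, Rojas and Wan [CGRW] counted roots for fixed $k$. Polynomial time for all $k$ was reached by Kopp, Randall, Rojas and Zhu [KRRZ] with randomization, and by Dwivedi, Mittal and Saxena [DMS] deterministically. Dwivedi and Saxena [DS] then computed $Z(T)$. These algorithms are polynomial in $\log p$, so we do not improve on them when $n=1$.

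2. **Two variables.** Robelle, Rojas and Zhu [RRZ] treated curves with separated variables. Chakrabarti and Saxena [CS] treated arbitrary plane curves. They count solutions in time polynomial in $p$ and $k$ when the degree is constant, and they also compute the zeta function.

3. **The general case.** These works leave open the case of unbounded degree in two variables, and the case of more variables. Theorems 1.1 and 1.3 settle both.

It is necessary to fix $n$ unless $\mathrm P=\#\mathrm P$, since counting the zeros of a cubic polynomial over $\mathbb F_2$ is $\#\mathrm P$-complete [EK]. We do not obtain a running time polynomial in $\log p$. Already for $n=2$ and $k=1$, that would require counting points on plane curves in time polynomial in $d$ and $\log p$, and we know no such algorithm.

### 1.4. Heuristics

We integrate one variable at a time. As in the cylindrical decomposition of Collins [Col], repeated resultants produce a discriminant in the first variable.

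On a disc far from the zeros of this discriminant, we move the fibres by isometries, so their volume is constant. Isometric trivializations of this kind appear in Halupczok's work [Hal]. What matters here is the cost. An unramified cover of degree $r$ of a disc splits after the radius is divided by a *polynomial* in $r$, a theorem of Dwork and Robba [DR]. Polynomially many discs therefore suffice.

On an annulus free of zeros, the volume is instead an exponential polynomial in the valuation of the parameter. To see this, we stratify each fibre by the cluster of roots nearest to a point and rescale each stratum. The roots have Puiseux expansions on a slightly smaller annulus. This is a quantitative form, for our covers, of a theorem of Lütkebohmert [Lüt]. Over $\mathbb C$, clusters over annuli were used to obtain polynomial bounds by Binyamini and Novikov [BN].

We prove the versions of these results that we need.

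### 1.5. Organization

Section 2 defines the discriminant. Section 3 treats discs, and Section 4 deduces the counting algorithm. Section 5 treats annuli, and Section 6 deduces the results on zeta functions.

## Notation

- $v$ is the valuation on $\mathbb C_p$ with $v(p)=1$, and $|x|=p^{-v(x)}$.
- $\Gamma$ is the group of continuous automorphisms of $\mathbb C_p$. Its fixed field is $\mathbb Q_p$.
- Haar measure on $\mathbb Q_p$ gives $\mathbb Z_p$ volume $1$.
- We discard any $f_i$ that is zero. If none remains, then $V_k=1$.

## 2. Projection

Let $R$ be a polynomial ring over $\mathbb Z$ in at most $n$ variables, and let $0\ne\Pi\in R[y]$. Write
$$
y(py-1)\,\Pi=g\,S_1^{m_1}\cdots S_q^{m_q},
$$
where $g\in R$ and the $S_i$ are non-associate irreducible polynomials of positive degree in $y$. Put $S=S_1\cdots S_q$. Let $r\ge2$ be its degree in $y$, let $a\in R$ be its leading coefficient, and let $y_1,\dots,y_r$ be its roots. Define $B_i\in R$ by
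$$
\sum_iB_iX^i=X^{-r}\operatorname{Res}_y\bigl(S(y),S(y+X)\bigr)=a^{2r}\prod_{i\ne i'}\bigl(X-(y_i-y_{i'})\bigr).
$$
Up to sign, $B_0/a^{2r}$ is the discriminant of $S/a$. In particular $B_0\neq0$.

**Definition 2.1.** The *projection* $\operatorname{pr}(\Pi)\in R$ is the product of $g$, of $a$, of the nonzero $B_i$, and of the nonzero elements among
$$
B_i^{\,l-j}B_l^{\,j-i}-B_j^{\,l-i}\qquad(0\le i<j<l\le r(r-1)).
\tag{2.1}
$$

Sections 3 and 4 use only the factors $g$, $a$ and $B_0$.

**Lemma 2.2.** *Let $\Pi$ have degree at most $D\ge2$ and coefficients of at most $\beta$ bits. Then $\operatorname{pr}(\Pi)$ has degree at most $D^c$ and coefficients of at most $D^c(\beta+\log_2p)$ bits. It can be computed in $(D(\beta+\log_2 p))^c$ bit operations.*

*Proof.* The polynomials $g$ and $S$ are obtained from contents and a gcd with the $y$-derivative. Passing to a divisor increases the bit length by $O_n(D)$, by Gelfond's inequality. The $B_i$ are coefficients of a determinant of size $2r\le 2D+4$. There are at most $r^6$ elements (2.1), with exponents at most $r^2$. Finally, gcds and resultants in a fixed number of variables can be computed in polynomial time [GG, Chapter 6]. ∎

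Given a nonzero polynomial $\Pi_n$ and a bounded measurable function $F_n$, both with last variable $x_n$, we define
$$
\Pi_{m-1}=\operatorname{pr}(\Pi_m),\qquad F_{m-1}(x')=\int_{\mathbb Z_p}F_m(x',y)\,dy .
\tag{2.2}
$$
Here $y=x_m$. Put $\Delta=2+\max_m\deg\Pi_m$, so that $r\le\Delta$ at every step. For both choices of $\Pi_n$ made below, Lemma 2.2 gives $\Delta\le(\nu d)^c$.

## 3. Volumes along discs

Let $\mathcal O(\rho)$ be the ring of power series over $\mathbb C_p$ that converge for $|t|<\rho$. By the theory of Newton polygons, the following are equivalent for $\varphi=\sum a_it^i\in\mathcal O(\rho)$:

- $\varphi$ is a unit;
- $\varphi$ has no zero in the disc;
- $a_0\neq0$ and $|a_i|\rho^i\le|a_0|$ for all $i$.

Thus a unit satisfies
$$
|\varphi(t)-\varphi(0)|\le|\varphi(0)|\,|t|/\rho .
\tag{3.1}
$$
The same holds over any complete algebraically closed extension of $\mathbb C_p$.

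### 3.1. Convergence of the roots

The next lemma is a form of the theorem of Dwork and Robba [DR].

**Lemma 3.1.** *Let $Q\in\mathcal O(\rho)[y]$ be monic of degree $r$, with discriminant a unit. Then $Q=\prod_i(y-y_i)$ with $y_i\in\mathcal O(\rho/r^2)$.*

*Proof.* Fix $\sigma\in p^{\mathbb Q}$ with $\sigma<\rho$. Let $H$ be the completion of the fraction field of $\mathcal O(\rho)$ for the norm $\|\sum a_it^i\|=\max|a_i|\sigma^i$. The derivation $d/dt$ extends to $H$ and to its algebraic closure $\overline H$. The map
$$
\tau(w)=\sum_{i\ge0}\frac{w^{(i)}}{i!}X^i
$$
is a ring homomorphism $\overline H\to\overline H[[X]]$.

Say that a finite extension $H'$ of $H$ *has radius* $\varrho$ if $\tau(w)$ converges for $\|X\|<\varrho$ for all $w\in H'$. It suffices to check this on $H$ and on generators of $H'$. Since $\tau(w)\tau(1/w)=1$, it implies
$$
\|w^{(i)}/i!\|\le\|w\|\varrho^{-i}\qquad(w\in H').
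\tag{3.2}
$$
Inequality (3.2) with $\varrho=\sigma$ holds termwise on $\mathcal O(\rho)$. It passes to quotients and to limits, so $H$ has radius $\sigma$. We consider two kinds of extension.

1. *An unramified extension $H(w)$ has radius $\sigma$.* Choose $w$ with an integral minimal polynomial $h$ whose reduction is separable. On any closed disc of radius less than $\sigma$, the coefficients of $\tau(h)-h$ have norm less than $1$, by (3.2). Hensel's lemma gives a root of $\tau(h)$ that converges on this disc and has constant term $w$. This root is $\tau(w)$.

2. *If $H'$ has radius $\varrho$ and $w\in H'^\times$, then $H'(w^{1/p})$ has radius $\varrho/p^2$.* Indeed, $\tau(w)=w(1+\varepsilon)$ with $\|\varepsilon(X)\|\le\|X\|/\varrho$. The binomial series for $(1+\varepsilon)^{1/p}$ converges when $\|\varepsilon\|<p^{-p/(p-1)}$, and $p/(p-1)\le2$.

Let $w\in\overline H$ be a root of $Q$, and consider the Galois closure of $H(w)/H$. The value group of $H$ is divisible, so the inertia group is a $p$-group [Neu, Chapter II, §9]. Its fixed field $H_1$ is unramified over $H$. Hence $H_1(w)/H_1$ is a tower of $\alpha$ cyclic extensions of degree $p$, with $p^\alpha\le r$. These are Kummer extensions, because $H\supset\mathbb C_p$. By (1) and (2), $H_1(w)$ has radius $\sigma/r^2$.

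It remains to pass from $H$ to the point $t=0$. Since the discriminant is a unit, $d/dt$ extends to $\mathcal O(\rho)[y]/(Q)$. In this ring write
$$
y^{(i)}/i!=\sum_{l<r}\varphi_{il}\,y^l,\qquad\varphi_{il}\in\mathcal O(\rho).
$$
Substitute the $r$ roots of $Q$ in $\overline H$ and invert the Vandermonde matrix. By (3.2), $\|\varphi_{il}\|\le C(r^2/\sigma)^i$, with $C$ independent of $i$.

Now $Q$ has $r$ roots in $\mathbb C_p[[t]]$, by Hensel's lemma. A root with constant term $w_0$ has $i$-th coefficient $\sum_l\varphi_{il}(0)w_0^l$, and $|\varphi_{il}(0)|\le\|\varphi_{il}\|$. So it converges for $|t|<\sigma/r^2$. Let $\sigma$ tend to $\rho$. ∎

### 3.2. Moving a fibre

In this section and the next, fix $k\ge1$. Take $\Pi_n=f_1\cdots f_\nu$, and let $F_n$ be the indicator function of
$$
\{x\in\mathbb Q_p^n: v(f_i(x))\ge k\text{ for all }i\}.
$$
A *disc path* of level $m$ and radius $\rho$ is a tuple $\gamma\in(\mathcal O(\rho)\cap\mathbb Q_p[[t]])^m$ such that $\Pi_m(\gamma)$ is a unit of $\mathcal O(\rho)$.

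**Lemma 3.2.** *Let $\gamma$ be a disc path of level $m-1$ and radius $\rho$, and put $\rho'=\rho/\Delta^3$. There are series $\eta_y\in\mathcal O(\rho')\cap\mathbb Q_p[[t]]$, indexed by $y\in\mathbb Z_p$, with $\eta_y(0)=y$ and the following properties.*

1. *For all but finitely many $y$, the tuple $(\gamma,\eta_y)$ is a disc path of level $m$ and radius $\rho'$.*
2. *For $t\in\mathbb Q_p$ with $|t|<\rho'$, the map $y\mapsto\eta_y(t)$ is a measure-preserving bijection of $\mathbb Z_p$.*

*Proof.* Use the notation of Section 2 for $\Pi_m$. Lemma 3.1 applies to $Q=S(\gamma,y)/a(\gamma)$. It gives roots $y_i\in\mathcal O(\rho/r^2)$ whose differences are units. One of the roots is $0$. Put $\delta_i=y_i-y_i(0)$. By (3.1), for $|t|<\rho'$ and $i\neq i'$,
$$
|\delta_i(t)-\delta_{i'}(t)|<|y_i(0)-y_{i'}(0)|/r .
\tag{3.3}
$$

For $y\in\mathbb Z_p$, let $\epsilon(y)=\min_i|y-y_i(0)|$, and let $C(y)$ be the set of indices attaining the minimum. Let $\bar\delta_y$ be the mean of the $\delta_i$ over $i\in C(y)$, and set $\eta_y=y+\bar\delta_y$.

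The group $\Gamma$ permutes the $y_i$ and preserves $C(y)$, so $\eta_y\in\mathbb Q_p[[t]]$. Since $|1/\#C(y)|\le r$, (3.3) gives, for $i\in C(y)$,
$$
|\bar\delta_y(t)-\delta_i(t)|<\epsilon(y)\quad\text{if }\epsilon(y)>0,\qquad \bar\delta_y=\delta_i\quad\text{if }\epsilon(y)=0.
\tag{3.4}
$$

(1) Suppose $\epsilon(y)>0$. For $i\in C(y)$ and any $i'$, we have $|y_i(0)-y_{i'}(0)|\le|y-y_{i'}(0)|$. By (3.3) and (3.4), $|\bar\delta_y(t)-\delta_{i'}(t)|<|y-y_{i'}(0)|$. Thus $\eta_y-y_{i'}$ has no zero in the disc. As $g(\gamma)$ and $a(\gamma)$ are units, so is $\Pi_m(\gamma,\eta_y)$.

(2) We claim that $|\eta_y(t)-\eta_{y'}(t)|=|y-y'|$. This is clear if $C(y)=C(y')$. Otherwise $|y-y'|\ge\max(\epsilon(y),\epsilon(y'))$. For $i\in C(y)$ and $i'\in C(y')$ we then have $|y_i(0)-y_{i'}(0)|\le|y-y'|$. By (3.3) and (3.4), $|\bar\delta_y(t)-\bar\delta_{y'}(t)|<|y-y'|$, which proves the claim.

Since $\eta_0=0$, the map is an isometry from $\mathbb Z_p$ to itself. It therefore permutes the residue classes modulo every power of $p$. ∎

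**Proposition 3.3.** *Let $\gamma$ be a disc path of level $m$ and radius $\rho$. Then $F_m(\gamma(t))=F_m(\gamma(0))$ for all $t\in\mathbb Q_p$ with $|t|<\rho/\Delta^{3(n-m)}$.*

*Proof.* We use descending induction on $m$. For $m=n$, each $f_i(\gamma)$ is a unit and so has constant absolute value. For a path of level $m-1$, Lemma 3.2 and the induction hypothesis give
$$
F_{m-1}(\gamma(t))=\int_{\mathbb Z_p}F_m(\gamma(t),\eta_y(t))\,dy=\int_{\mathbb Z_p}F_m(\gamma(0),y)\,dy=F_{m-1}(\gamma(0)).\qquad∎
$$

## 4. Application 1: Counting solutions modulo $p^k$

**Theorem 4.1.** *The number $N_k$ can be computed deterministically in $(\nu d\,b\,k\,p)^c$ bit operations.*

*Proof.* We compute $V_k=\int_{\mathbb Z_p}F_1$. First compute $\Pi_1\in\mathbb Z[x_1]$ by Lemma 2.2. Put $\theta=\Delta^{3(n-1)}$, and let $h\ge1$ be minimal with $p^h>\theta$.

Call a residue class $w+p^j\mathbb Z_p$, with $0\le w<p^j$ and $j\le k$, *final* if one of the following holds:

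- $j=k$;
- $\Pi_1$ has no root $\alpha\in\mathbb C_p$ with $v(\alpha-w)>j-h$.

The second condition is easy to test. If $\Pi_1(w+t)=\sum a_it^i$, it says that $a_0\ne0$ and $v(a_i)+i(j-h)\ge v(a_0)$ for all $i$.

The function $F_1$ is constant on a final class. If $j=k$, this follows from the definition of $F_n$. Otherwise apply Proposition 3.3 to the path $w+t$, of radius $p^{h-j}$.

Start from $\mathbb Z_p$, and split every class that is not final into its $p$ subclasses. For a fixed root $\alpha$ and a fixed $j$, the points $w\in\mathbb Z_p$ with $v(\alpha-w)>j-h$ lie in at most $p^{h-1}\le\theta$ classes modulo $p^j$. Hence at most $k\Delta\theta$ classes are split. We obtain a partition of $\mathbb Z_p$ into at most $1+pk\Delta\theta$ final classes, and
$$
V_k=\sum_{w+p^j\mathbb Z_p}p^{-j}F_1(w),
$$
where the sum runs over this partition.

If $n=1$, we evaluate $F_1(w)$ directly. If $n>1$, then $F_1(w)$ is the volume $V_k$ for the polynomials $f_i(w,x_2,\dots,x_n)$. These have $n-1$ variables, degree at most $d$, and coefficients of $b+O(dk\log p)$ bits. We compute it recursively, forming the projections anew. There are polynomially many recursive calls, each of polynomial size, so the theorem follows by induction on $n$. ∎

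## 5. Volumes along annuli

### 5.1. Series on an annulus

Let $I\subset\mathbb R$ be an open interval, possibly unbounded. Let $I^L$ be the set of $s$ with $[s-L,s+L]\subset I$.

Let $\mathcal A(I)$ be the ring of series $\varphi=\sum_qa_qz^q$ over $\mathbb C_p$ with the following two properties. The exponents $q$ are rational with a common denominator. For every $s\in I$, $v(a_q)+qs\to\infty$ as $|q|\to\infty$.

The function $v_s(\varphi)=\min_q(v(a_q)+qs)$ is a valuation on $\mathcal A(I)$. For $\varphi\ne0$ it is continuous, concave and piecewise affine in $s$. We use four elementary facts.

**(A1)** The series $\varphi$ is a unit if and only if $s\mapsto v_s(\varphi)$ is affine. In that case one term strictly dominates throughout $I$, and we call its exponent the *slope* of $\varphi$. Adding a series of strictly larger valuation at every $s$ gives a unit with the same valuation.

**(A2)** If $\varphi$ and $\varphi-1$ are units, then the sign of $v_s(\varphi)$ in $\{-,0,+\}$ is independent of $s$. Otherwise $v_s(\varphi-1)$ would have a corner.

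**(A3)** Suppose $v_s(\varphi)\ge\alpha+\kappa s$ on $I$, and every exponent $q\neq\kappa$ of $\varphi$ satisfies $|q-\kappa|\ge1/M$. Then
$$
v_s(\varphi-a_\kappa z^\kappa)\ge\alpha+\kappa s+L/M\quad\text{on }I^L.
$$
To see this, apply the hypothesis to each term at $s-L$ or $s+L$.

**(A4)** Fix a compatible system of powers $p^q\in\mathbb C_p$, $q\in\mathbb Q$. For $j\in I\cap\mathbb Z$ put $\varphi[j]=\sum a_qp^{qj}$. This is a ring homomorphism. It satisfies $v(\varphi[j])\ge v_j(\varphi)$, with equality for units.

### 5.2. Puiseux expansions of the roots

Let $Q\in\mathcal A(I)[y]$ be monic of degree $r\ge2$, with integer exponents. For each $s$, we take its roots in an algebraic closure of the $v_s$-completion of the fraction field. We impose the following condition.

**(H)** There is a finite set $\mathcal L$ of affine functions on $I$, no two of which agree at any point, such that the $v_s$-valuation of the difference of any two roots of $Q$ is $\ell(s)$ for some $\ell\in\mathcal L$. These functions have rational constant terms, and each slope has denominator at most $r^2$.

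A continuous function on a subinterval whose value at each $s$ is some $\ell(s)$ must then coincide with a single $\ell\in\mathcal L$.

Let $J\subset I$ be an open interval. A monic divisor $U\in\mathcal A(J)[y]$ of $Q$ is a *disc factor* if, for every $s\in J$, its roots are exactly the roots of $Q$ lying in some disc.

**Lemma 5.1.** *Assume* (H).

1. *The exponents occurring in a disc factor have a common denominator at most $r$.*
2. *We have $Q=\prod_i(y-y_i)$ with $y_i\in\mathcal A(I^{2r^6})$. For $i\ne i'$, the function $s\mapsto v_s(y_i-y_{i'})$ belongs to $\mathcal L$.*

*Proof.* (1) A character $\chi:\mathbb Q/\mathbb Z\to\mathbb C_p^\times$ acts on $\mathcal A(J)$ by $z^q\mapsto\chi(q)z^q$. It fixes $Q$ and preserves every $v_s$. So it carries a disc factor $U$ to a disc factor of the same degree. Two discs are nested or disjoint, so this factor is equal or coprime to $U$. Hence the orbit of $U$ has at most $r$ elements. The size of the orbit is the least common denominator of the exponents.

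(2) We show that a disc factor $U$ over $J$, of degree $m\ge2$, is a product of disc factors of smaller degree over $J^{L}$, where $L=2r^5$. Starting from $U=Q$, at most $r$ rounds then split $Q$. The last assertion follows by continuity.

The least valuation of a difference of roots of $U$ is continuous in $s$. Indeed, it is read from the Newton polygon of a polynomial over $\mathcal A(J)$. It therefore equals $v(\beta)+\kappa s$, for some $\beta\in\mathbb C_p^\times$ and some $\kappa$ of denominator at most $r^2$. Let $\eta\in\mathcal A(J)$ be the mean of the roots of $U$, and put
$$
U^*(w)=(\beta z^\kappa)^{-m}\,U(\eta+\beta z^\kappa w)=\sum_i\varphi_iw^{m-i}.
$$
The least valuation of a difference of roots of $U^*$ is $0$. The roots have sum zero, so each has valuation at least $-v(m)\ge-r$. Hence $v_s(\varphi_i)\ge-ir$ on $J$. By (1), the nonzero exponents of $\varphi_i$ have absolute value at least $r^{-3}$.

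Let $U_0\in\mathbb C_p[w]$ be obtained by replacing each $\varphi_i$ with its constant term. Let $w_0$ be a root of $U_0$, so that $v(w_0)\ge-r$. By (A3), on $J^L$ all coefficients of
$$
U^*(w+w_0)-U_0(w+w_0)
$$
have valuation at least $L/r^3-r^2>0$.

In particular $v_s(U^*(w_0))>0$, so some root of $U^*(w+w_0)$ has positive valuation. All its roots are then integral, and at least one has valuation $0$. Thus $U^*(w+w_0)$ is integral. It is congruent to a constant polynomial whose reduction has at least two distinct roots.

Apply Hensel's lemma over each compact subinterval of $J^L$. The factorizations are unique, so they glue. This splits $U^*(w+w_0)$ over $\mathcal A(J^L)$ according to the roots of the reduction. The corresponding factors of $U$ are disc factors of smaller degree. ∎

### 5.3. Exponential polynomials

Let $\mathcal E(N)$ be the complex vector space spanned by the functions $j\mapsto j^\mu\lambda^j$ on $\mathbb Z$, where $0\le\mu<N$ and
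$$
\lambda^e=p^h\quad\text{for some integers }1\le e\le N,\ |h|\le N.
$$
Its dimension is at most $3N^4$. It is the solution space of a linear recurrence whose order equals this dimension. A function on a set of integers is *$N$-tame* if it is the restriction of an element of $\mathcal E(N)$.

**Lemma 5.2.**

1. *Sums and integrals of $N$-tame functions on a fixed set are $N$-tame. A product of two is $2N^2$-tame.*
2. *If $E\in\mathcal E(N)$ and $l,\kappa\in\mathbb Z$ with $|\kappa|\le N$, then $j\mapsto E(l+\kappa j)$ is $N^2$-tame.*
3. *If $e\le N$ and $j\mapsto G(j_0+ej)$ is $N$-tame for each $0\le j_0<e$, then $G$ is $N^2$-tame.*
4. *Let $M=\dim\mathcal E(N)$. There are $E_0,\dots,E_{M-1}\in\mathcal E(N+1)$ with the following property. If $G$ is $N$-tame on $\mathbb Z\cap[l_1,l_2)$ and $l_2-l_1\ge M$, then*
$$
\sum_{l_1\le l<l_2}G(l)=\sum_{i<M}G(l_1+i)\,E_i(l_2-l_1).
$$
*If $l_2=\infty$ and $G(l)=O(p^{-l})$, the same formula holds with constants, depending only on $N$ and $p$, in place of the $E_i(l_2-l_1)$.*

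*Proof.* Parts (1) and (2) follow from the definition and finite dimensionality. For (3), expand the indicator function of a class modulo $e$ in $e$-th roots of unity.

For (4), the space $\mathcal E(N)$ is invariant under translation, and its elements are determined by their values at $0,\dots,M-1$. Take the basis dual to these evaluations, and let the $E_i$ be its partial sums. In the infinite case only those $\lambda$ with $|\lambda|<1$ occur in $G$. On the corresponding subspace, summation over $l\ge0$ is a linear form. ∎

### 5.4. The volume along a path

We now add a first variable $u=x_0$. In (2.2) we take
$$
\Pi_n=u\prod_if_i(f_i-u),
$$
and we let $F_n$ be the indicator function of $\{(u,x): v(f_i(x))\ge v(u)\text{ for all }i\}$. Then $F_0(p^k)=V_k$.

**Definition 5.3.** An *$N$-path* of level $m$ on $I$ is a tuple $\gamma\in\mathcal A(I)^{m+1}$ with coefficients in $\mathbb Q_p$ and integer exponents, such that every irreducible factor of $\Pi_m$, evaluated at $\gamma$, is a unit whose slope has absolute value at most $N$.

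**Proposition 5.4.** *There are integers $c_0,\dots,c_n$, depending only on $n$, with the following property. If $N\ge\Delta$ and $\gamma$ is an $N$-path of level $m$ on $I$, then $j\mapsto F_m(\gamma[j])$ is $N^{c_m}$-tame on $\mathbb Z\cap I^{N^{c_m}}$.*

*Proof.* For $m=n$, apply (A2) to $f_i/u$. Together with (A4), it shows that $F_n(\gamma[j])$ is constant.

Assume the result at level $m$, and let $\gamma$ be an $N$-path of level $m-1$. Call a function *tame* if it is $N^c$-tame on $\mathbb Z\cap I^{N^c}$. We use the notation of Section 2 for $\Pi_m$, so that $r\le N$.

**Step 1. The roots.** Put $Q=S(\gamma,y)/a(\gamma)$. The nonzero $B_i$ give units $B_i(\gamma)$, with integer slopes of absolute value at most $N^2$.

Consider three nonzero $B_i,B_j,B_l$ with $i<j<l$. The ratio $B_i^{l-j}B_l^{j-i}/B_j^{l-i}$, evaluated at $\gamma$, is either $1$ or satisfies the hypothesis of (A2), because of the factors (2.1). So the sign of its valuation is independent of $s$.

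It follows that the Newton polygon of $\sum B_i(\gamma)X^i$ has its vertices at the same indices for all $s\in I$. Hence (H) holds, with slopes of absolute value at most $2N^2$.

By Lemma 5.1, $Q=\prod(y-y_i)$ over $I_1=I^{2r^6}$. The exponents of each $y_i$ have a common denominator at most $r$. The functions
$$
\ell_{ii'}(s)=v_s(y_i-y_{i'})
$$
are affine, and any two are either equal or nowhere equal. We put $\ell_{ii}=\infty$. Two of the roots are the constants $0$ and $1/p$.

**Step 2. Stratification.** A *cluster* is a nonempty set $C$ of indices such that $\ell_{ii'}>\ell_{ii''}$ whenever $i,i'\in C$ and $i''\notin C$. Two clusters are nested or disjoint. For a proper cluster put
$$
\ell=\min_{i,i'\in C}\ell_{ii'},\qquad\ell^-=\max_{i\in C,\ i''\notin C}\ell_{ii''}.
$$
Then $\ell>\ell^-$, and $\ell=\infty$ exactly when $C$ is a singleton.

The set $C_0=\{i:v_s(y_i)>-1\}$ is independent of $s$, since the constant $-1$ is one of the $\ell_{ii'}$. It is a cluster with $\ell^-=-1$.

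For a cluster $C\subset C_0$, let $R_C(j)$ be the set of $y\in\mathbb Q_p$ whose nearest points among the $y_i[j]$ are exactly those with $i\in C$. Equivalently,
$$
v(y-y_i[j])\text{ has a common value }l>\ell^-(j)\text{ for all }i\in C.
\tag{5.1}
$$
These sets partition $\mathbb Z_p$. It therefore suffices to prove, for each cluster $C\subset C_0$, that
$$
G(j)=\int_{R_C(j)}F_m(\gamma[j],y)\,dy
$$
is tame. Fix $C$. Write $\ell^-(s)=\alpha^-+\kappa^-s$ and, if $C$ is not a singleton, $\ell(s)=\alpha+\kappa s$.

**Step 3. A rational centre.** The polynomial $Q_C=\prod_{i\in C}(y-y_i)$ is a disc factor. By Lemma 5.1(1), there is an integer $e\le r^5$ clearing the denominators of its exponents, of $\kappa^-$, and of $\kappa$.

By Lemma 5.2(3), we may treat each class $j_0$ modulo $e$ separately. Substitute $z^q\mapsto p^{j_0q}z^{eq}$, rescale the intervals accordingly, and replace $N$ by $N^6$. All the properties recorded in Step 1 are preserved. Now $Q_C$ has integer exponents, and $\kappa,\kappa^-\in\mathbb Z$.

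The group $\Gamma$ acts on coefficients. It permutes the $y_i$ and the clusters. Suppose that $\sigma C\ne C$ for some $\sigma\in\Gamma$. Since $Q_C$ has integer exponents, $\sigma$ carries the set $\{y_i[j]\}_{i\in C}$ to the disjoint set $\{y_i[j]\}_{i\in\sigma C}$. But $\sigma$ preserves the set of roots nearest to any point of $\mathbb Q_p$. So $R_C(j)$ is empty for every $j$, and $G=0$.

We may therefore assume that $C$ is $\Gamma$-stable. The mean $\eta$ of the $y_i$ over $i\in C$ then has coefficients in $\mathbb Q_p$ and integer exponents. It satisfies
$$
v_s(y_i-\eta)\ge\ell(s)-r\qquad(i\in C).
\tag{5.2}
$$

**Step 4. Lifting paths.** Let $\psi\in\mathcal A(J)$, with $J\subset I_1$, have coefficients in $\mathbb Q_p$ and integer exponents. Suppose all the $\psi-y_i$ are units whose slopes have absolute value at most $2N^2$.

An irreducible factor of $\Pi_m$ either divides $g$, or becomes a divisor of $a$ times a product of some of the $y-y_i$. Hence $(\gamma,\psi)$ is a $3N^3$-path of level $m$ on $J$.

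For fixed $j$, the same holds for $(\gamma[j],\psi)$ on any interval $J$ where the $\psi-y_i[j]$ are such units.

Put $K=(3N^3)^{c_m}$. By induction, $F_m$ is $K$-tame along each of these paths on $\mathbb Z\cap J^K$.

**Step 5. Rescaling at the inner radius.** Suppose $C$ is not a singleton. By (5.2) and (A3), on $I_2=I_1^{r(r+1)}$ we have
$$
y_i-\eta=\beta_iz^\kappa+\varepsilon_i,\qquad\beta_i\in\mathbb C_p,\quad v_s(\varepsilon_i)>\ell(s)\qquad(i\in C).
$$
Let $Y$ be the set of $y'\in\mathbb Q_p$ for which $v(y'-\beta_i)$ has a common value $l'(y')\le\alpha$ for all $i\in C$. This set does not depend on $j$. The common value in (5.1) is necessarily at most $\ell(j)$. Hence, for $j\in\mathbb Z\cap I_2$,
$$
R_C(j)=\{\eta[j]+p^{\kappa j}y' : y'\in Y,\ l'(y')+\kappa j>\ell^-(j)\}.
\tag{5.3}
$$

For $y'\in Y$ put $\psi_{y'}=\eta+y'z^\kappa$. For $i\in C$, the series $\psi_{y'}-y_i$ is a unit of valuation $l'(y')+\kappa s$. Consider any subinterval of $I_2$ on which this valuation exceeds $\ell^-(s)$. There, for $i''\notin C$, the series $\psi_{y'}-y_{i''}$ is a unit of valuation $\ell_{ii''}$. So Step 4 applies to $\psi_{y'}$ on such a subinterval.

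If $\kappa=\kappa^-$, the condition in (5.3) is $l'(y')>\alpha^-$, which does not involve $j$. Then
$$
G(j)=p^{-\kappa j}\int_{y'\in Y,\ l'(y')>\alpha^-}F_m\bigl((\gamma,\psi_{y'})[j]\bigr)\,dy'
$$
is tame, by Step 4 and Lemma 5.2(1).

**Step 6. Summing over shells.** It remains to treat the case $\kappa\ne\kappa^-$ and the case where $C$ is a singleton. In the latter case put $I_2=I_1$. Set
$$
M=\dim\mathcal E(2K),\qquad L=2K+M+r+5,\qquad I_3=I_2^{L}.
$$
The function $\ell-\ell^-$ is either infinite, or positive on $I_2$ with nonzero integer slope. Hence $\ell-\ell^->L$ on $I_3$. For $j\in\mathbb Z\cap I_3$ put
$$
l_0(j)=\lfloor\alpha^-\rfloor+1+\kappa^-j,\qquad l_1(j)=l_0(j)+K+1,\qquad l_2(j)=\lfloor\alpha\rfloor-r-K-1+\kappa j,
$$
with $l_2=\infty$ for a singleton. Then $l_2(j)-l_1(j)\ge M$.

By (5.2), the points of $R_C(j)$ whose common value in (5.1) is less than $l_2(j)$ form the complete shells
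$$
\eta[j]+p^l\mathbb Z_p^\times,\qquad l_0(j)\le l<l_2(j).
$$
Consequently
$$
G(j)=G_{\rm in}(j)+\sum_{l_0(j)\le l<l_2(j)}W(j,l),\qquad W(j,l)=p^{-l}\int_{\mathbb Z_p^\times}F_m(\gamma[j],\eta[j]+\omega p^l)\,d\omega .
$$
Here $G_{\rm in}=0$ for a singleton. Otherwise $G_{\rm in}$ is the integral over the part of (5.3) with $l'(y')\ge\lfloor\alpha\rfloor-r-K-1$.

We now use three families of paths.

- *Inner paths.* For the $y'$ occurring in $G_{\rm in}$, we have $l'(y')+\kappa s>\ell^-(s)$ throughout $I_3$. So $G_{\rm in}$ is tame, exactly as in Step 5.

- *Outer paths.* Fix $0\le i\le K+M$ and $\omega\in\mathbb Z_p^\times$, and put $\psi=\eta+\omega p^{\lfloor\alpha^-\rfloor+1+i}z^{\kappa^-}$. On $I_3$, the valuation of $\psi-\eta$ lies strictly between $\ell^-(s)$ and $\ell(s)-r$. By (5.2), Step 4 applies to $\psi$. Hence $j\mapsto W(j,l_0(j)+i)$ is tame, with a constant independent of $i$.

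- *Paths within a fibre.* Fix $j$ and $\omega$. Step 4 applies to $(\gamma[j],\eta[j]+\omega z)$ on the interval $(\ell^-(j),\ell(j)-r)$. Hence $l\mapsto W(j,l)$ is $2K$-tame on $\mathbb Z\cap[l_1(j),l_2(j))$.

By the last point and Lemma 5.2(4),
$$
\sum_{l_1(j)\le l<l_2(j)}W(j,l)=\sum_{i<M}W(j,l_1(j)+i)\,E_i\bigl(l_2(j)-l_1(j)\bigr).
$$
For a singleton the $E_i$ are replaced by constants, since $0\le W(j,l)\le p^{-l}$.

The first factor of each term on the right is tame, by the outer paths. The second is tame by Lemma 5.2(2). The remaining terms of $G$, with $l_0(j)\le l<l_1(j)$, are also covered by the outer paths. So $G$ is tame by Lemma 5.2(1).

Every parameter and every shortening of the interval above is bounded by a power of $N$ whose exponent depends only on $c_m$. This completes the induction. ∎

## 6. Application 2: The Igusa zeta function

**Theorem 6.1.** *There is an integer $N\le(\nu d)^c$ such that, for every prime $p$, the sequence $V_k$ is $N$-tame on the integers $k\ge Nb$. In particular,*
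$$
P(T)\prod_{1\le e\le N,\ |h|\le N}(1-p^hT^e)^N
$$
*is a polynomial, and $P(T)$ is a quotient of polynomials of degree at most $(\nu d)^c\,b$.*

*Proof.* By Lemma 2.2, the nonzero polynomial $\Pi_0\in\mathbb Z[u]$ has coefficients of at most $(\nu d)^c(b+\log_2p)$ bits. Let $A$ be the valuation of its lowest nonzero coefficient. Then $A\le(\nu d)^c(b+1)$.

On $I=(A,\infty)$, every irreducible factor of $\Pi_0$, evaluated at $u=z$, is dominated by its lowest term. So $u=z$ is a $\Delta$-path of level $0$ on $I$. By Proposition 5.4, $V_k=F_0(p^k)$ is $\Delta^{c_0}$-tame for $k>A+\Delta^{c_0}$. The assertions follow, since $\Delta\le(\nu d)^c$. ∎

**Theorem 6.2.** *The rational functions $P(T)$ and $Z(T)$ can be computed deterministically in $(\nu d\,b\,p)^c$ bit operations.*

*Proof.* Let $D\le(\nu d)^cb$ be the degree bound of Theorem 6.1. Compute $V_0,\dots,V_{2D}$ by Theorem 4.1. Then find $U_1,U_2\in\mathbb Q[T]$ of degree at most $D$ such that
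$$
U_2(0)=1,\qquad U_2\,P\equiv U_1\pmod{T^{2D+1}} .
$$
This is a system of linear equations with rational coefficients of polynomial size, and it is solvable by Theorem 6.1.

For any two solutions, $U_1U_2'-U_1'U_2$ has degree at most $2D$ and is divisible by $T^{2D+1}$. So it vanishes, and $P=U_1/U_2$. Finally, $Z(T)=(1-(1-T)P(T))/T$. ∎
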